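# Subgroups, homomorphisms and homogeneous spaces of regular Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We embed the unit group of every locally convex algebra that satisfies a mild growth condition into a regular Lie group biholomorphic to a vector space. Three consequences follow.

- Every σ-compact locally compact group and every abelian topological group is a subgroup of a regular Lie group.
- Continuous homomorphisms between regular Fréchet–Lie groups need not be smooth, and the topological group does not determine the Lie group.
- The quotient of a regular Fréchet–Lie group by a regular subgroup that is a split submanifold need not be a smooth manifold.

We also give negative answers to Milnor's questions on kernels and on simply connected groups with isomorphic Lie algebras, and we construct an abelian Fréchet–Lie group without an exponential function.

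## 1. Introduction

Manifolds and Lie groups are modelled on Hausdorff locally convex spaces, as in [Mi84, Ne06, Gl15]. A *Lie subgroup* is a subgroup that is a submanifold. A submanifold is *split* if it is modelled on a complemented subspace.

Put $I=[0,1]$. A Lie group with Lie algebra $\mathfrak g$ is *regular* if the equation $\eta'=\eta.\xi$, $\eta(0)=1$ has a solution for every $\xi\in C^\infty(I,\mathfrak g)$, and $\eta(1)$ depends smoothly on $\xi$. All regular groups constructed here have the stronger property in which $C^\infty(I,\mathfrak g)$ is replaced by $C(I,\mathfrak g)$.

### Previously known results

**Homogeneous spaces.** Let $H\le G$ be a split submanifold. Using Frobenius theorems of Eyni, Glöckner [Gl15, Theorem G] proved that $G/H$ has a manifold structure making $\pi\colon G\to G/H$ a submersion in two cases: when $H$ is a Banach–Lie group, and when $H$ is regular and $\mathfrak g/\mathfrak h$ is a Banach space. For general homogeneous spaces, [Gl06, §7] proposes as a minimal requirement that the manifold structure be *final*. This means that a map $f$ from $G/H$ to a manifold is smooth if and only if $f\circ\pi$ is smooth. A structure making $\pi$ a submersion is final [Gl15, Lemma 1.8].

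**Subgroups.** Locally compact subgroups of locally exponential Lie groups are Lie groups (Neeb; see [Gl06, §7]). The general case is the Locally Compact Subgroup Problem [Ne06, FP9]. It has also been asked whether a Lie group can have nontrivial torsion subgroups in every identity neighbourhood. Glöckner [Gl07] excluded this for direct limits of finite-dimensional Lie groups.

**Homomorphisms.** Milnor [Mi82] asked whether continuous homomorphisms between Lie groups are smooth, and whether kernels are Lie subgroups (see [Gl06, §§6–7]). He proved both statements for locally exponential groups. Hölder continuous homomorphisms are smooth [Gl05].

**Exponential functions.** Milnor also asked, for complete model spaces, whether a smooth exponential function always exists, and whether simply connected Lie groups with isomorphic Lie algebras are isomorphic. Counterexamples with incomplete model spaces appear in [Gl12]. Han and Saluta [HS26] recently found a non-regular Lie group, and a Lie group without an exponential function, with complete model spaces. Their examples are neither metrizable nor abelian.

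### New results

A subset $K$ of a topological group is *thin* if for every identity neighbourhood $W$ there is an identity neighbourhood $W'$ with $g^{-1}W'g\subseteq W$ for all $g\in K$.

**Theorem A.** *Let $\Gamma$ be a Hausdorff topological group that is a countable union of thin sets, one of which is an identity neighbourhood. Then $\Gamma$ is topologically isomorphic to a subgroup of a regular complex Lie group that is biholomorphic to a complete locally convex space. If $\Gamma$ is metrizable, this space can be taken Fréchet.*

Compact sets are thin, so Theorem A covers all σ-compact locally compact groups, whose images are automatically closed. It also covers all abelian topological groups and all groups with a bi-invariant metric. For example, $\mathbb Z_p$, $\mathrm{SL}_n(\mathbb Q_p)$ and $(\mathbb Z/2)^{\mathbb N}$ are closed subgroups of regular Fréchet–Lie groups. The last example shows that small torsion subgroups occur.

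**Theorem B.**

1. *Some regular Fréchet–Lie group has a continuous, nowhere differentiable one-parameter subgroup.*
2. *There are two connected regular Fréchet–Lie groups that are isomorphic as topological groups but not as Lie groups.*
3. *There is a smooth homomorphism from $(\ell^2,+)$ to a regular Fréchet–Lie group whose kernel is not a Lie subgroup.*

**Theorem C.** *There are a regular Lie group $G$, a regular Lie subgroup $H$, and a diffeomorphism of $G$ onto a separable Fréchet space that takes $H$ onto a complemented linear subspace, such that $G/H$ has no final smooth manifold structure. In particular, no manifold structure makes $G\to G/H$ a submersion.*

**Theorem D.**

1. *There is a contractible abelian Lie group, modelled on a nuclear Fréchet space $X$, that has no exponential function. It has the same Lie algebra as $(X,+)$ but is not isomorphic to it.*
2. *There is an abelian Lie group with complete model space whose exponential function exists and is discontinuous.*

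To my knowledge all four theorems are new. Theorems B and D give negative answers to all the questions of Milnor that [Gl06] records as open. The first counterexamples to regularity and to the existence of an exponential function, for complete model spaces, are those of [HS26].

Theorems A–C rest on one construction, Theorem 3.1. It combines the Eilenberg swindle, familiar from Kuiper's theorem [Ku65], with the classical parametrization of a path group by logarithmic derivatives (see [Gl12, Theorem A]). Theorem D is independent and elementary.

We use the standard calculus of [GN26]. A map between complete complex locally convex spaces is *holomorphic* if it is continuous and holomorphic on every complex affine line. Such maps are complex analytic and smooth [BS71, GN26].

## 2. Moderate algebras

**Definition.** A *moderate algebra* is a complete Hausdorff complex locally convex space $A$ with a unital associative algebra structure that has the following property. For every continuous seminorm $p$ there is a continuous seminorm $q$ with

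$$p(a_1\cdots a_n)\le \sqrt{n!}\;q(a_1)\cdots q(a_n)\qquad(n\ge1,\ a_i\in A).\tag{1}$$

It suffices to check (1) for a fundamental system of seminorms $p$. The case $n=2$ shows that multiplication is continuous.

The condition is related to the growth condition of [GN12], but here the unit group $A^\times$ need not be open. We give $A^\times$ the group topology induced by $u\mapsto(u,u^{-1})\in A\times A$.

**Lemma 2.1.** *Unital Banach algebras are moderate. Products and closed unital subalgebras of moderate algebras are moderate. If $A$ is moderate and $S$ is a unital Banach algebra, then $C^1(I,A)$ and the completed projective tensor product $S\hat\otimes A$ are moderate.*

*Proof.* The first two statements are clear. On $C^1(I,A)$ use the seminorms $\sup p(f)+\sup p(f')$ and the product rule. On $S\otimes A$, inequality (1) holds for elementary tensors, with the projective seminorms $\|\cdot\|\otimes p$ and $\|\cdot\|\otimes q$. It extends to all tensors by multilinearity and the definition of these seminorms, and then to the completion by continuity. ∎

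**Lemma 2.2.** *Let $A$ be moderate. For each $a\in C(I,A)$ there is a unique $E(a)\in C^1(I,A)$ with*

$$E(a)'=E(a)a,\qquad E(a)(0)=1.$$

*It is a unit of $C^1(I,A)$. The maps $a\mapsto E(a)$ and $a\mapsto E(a)^{-1}$ from $C(I,A)$ to $C^1(I,A)$ are holomorphic.*

*Proof.* Write $\|a\|_q=\sup_t q(a(t))$. Integrating over $0\le t_1\le\dots\le t_n\le t$, put

$$E(a)(t)=1+\sum_{n\ge1}\int a(t_1)\cdots a(t_n),\qquad F(a)(t)=1+\sum_{n\ge1}(-1)^n\int a(t_n)\cdots a(t_1).$$

The $n$-th terms are continuous polynomials in $a$, with $\|\cdot\|_p$ at most $\|a\|_q^n/\sqrt{n!}$. So for each $p$ the series converge in $\|\cdot\|_p$, uniformly on $\|\cdot\|_q$-balls. Hence $E$ and $F$ are holomorphic into $C(I,A)$. The series give $E(a)'=E(a)a$ and $F(a)'=-aF(a)$, so $E$ and $F$ are also holomorphic into $C^1(I,A)$.

The derivative of $E(a)F(a)$ vanishes, so $E(a)F(a)=1$. The curve $y=F(a)E(a)-1$ satisfies $y(t)=\int_0^t(ya-ay)$. Iterating this $n$ times gives

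$$\|y\|_p\le \frac{\sqrt{(n+1)!}}{n!}\,(2\|a\|_q)^n\|y\|_q\longrightarrow0.$$

Thus $F(a)=E(a)^{-1}$. Finally, any solution $\eta$ satisfies $(\eta F(a))'=0$, which gives uniqueness. ∎

**Example 2.3 (slowly growing functions).** For $s\ge1$ put

$$w_0(s)=s,\qquad w_{k+1}(s)=\sqrt{1+\log w_k(s)}.$$

Then $1\le w_{k+1}\le w_k$, and $w_k(s)\to\infty$ as $s\to\infty$. The inequality $(1+\log w)^n\le n!\,e\,w$ gives

$$w_{k+1}^n\le2\sqrt{n!}\,w_k.\tag{2}$$

Let $J\subseteq[1,\infty)$ be closed and unbounded, and let $D$ be a unital Banach algebra. Let $\Lambda(J,D)$ be the space of continuous $f\colon J\to D$ such that $\|f(s)\|=o(w_k(s))$ for every $k$. It is a Fréchet space under the increasing norms $\|f\|_k=\sup_s\|f(s)\|/w_k(s)$. It contains all bounded continuous functions, and it is separable if $D$ is. By (2), it is a moderate algebra under pointwise multiplication.

## 3. Unit groups with a global chart

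**Theorem 3.1.** *Every moderate algebra $A$ is a closed unital subalgebra of a moderate algebra $B$ with the following properties.*

1. *The group $\mathcal G(A):=B^\times$ is a regular complex Lie group, biholomorphic to a complete locally convex space $V$.*
2. *A map $f$ into $\mathcal G(A)$ is continuous, $C^k$ or holomorphic if and only if $f$ and its pointwise inverse have that property as maps into $B$.*
3. *Central elements of $A$ are central in $B$.*

*In particular, $A^\times$ is a closed topological subgroup of $\mathcal G(A)$. If $A$ is Fréchet, or separable Fréchet, then so is $V$.*

*Proof.* **Step 1: an auxiliary algebra.** Choose isometries $s_j$ $(j\in\mathbb Z)$ of $\ell^2$ whose ranges form an orthogonal decomposition of $\ell^2$. For $K\subseteq\mathbb Z$, the strongly convergent sum

$$\alpha_K(x)=\sum_{j\in K}s_jxs_j^*$$

defines a contractive $*$-endomorphism of $\mathcal B(\ell^2)$. The endomorphism $\alpha:=\alpha_{\mathbb Z}$ is unital. If $K\cap L=\emptyset$, then

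$$\alpha_{K\cup L}=\alpha_K+\alpha_L,\qquad \alpha_K(x)\alpha_L(y)=0.\tag{3}$$

Put

$$K_1=2\mathbb Z,\quad K_2=1+2\mathbb Z,\quad L_1=1+4\mathbb Z,\quad L_2=4\mathbb Z,\quad M_i=K_i\sqcup L_i.$$

The sets $M_i$ and $L_i$ are infinite and have infinite complements. So some permutation $\tau_i$ of $\mathbb Z$ maps $M_i$ onto $L_i$. By the spectral theorem, the unitary $\sum_js_{\tau_i(j)}s_j^*$ equals $e^{b_i}$ for some bounded operator $b_i$. Then

$$e^{b_i}\alpha_{M_i}(x)e^{-b_i}=\alpha_{L_i}(x).\tag{4}$$

Let $S\subseteq\mathcal B(\ell^2)$ be the smallest unital $C^*$-subalgebra that contains $b_1,b_2$ and the compact operators, and is invariant under $\alpha,\alpha_{K_i},\alpha_{L_i},\alpha_{M_i}$. It is separable, its centre is $\mathbb C1$, and it does not depend on $A$.

**Step 2: a null-homotopy of $\alpha$.** Put $R=S\hat\otimes A$. Regard $S$ as $S\otimes1$, and extend the seven endomorphisms to $R$ as $\alpha_K\otimes\mathrm{id}$. Identities (3) and (4) remain valid.

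The maps $\theta_K(u)=1+\alpha_K(u-1)$ are multiplicative and fix $1$. By (3) and (4),

$$\alpha(u)=\theta_{K_1}(u)\theta_{K_2}(u),\qquad \theta_{M_i}(u)=\theta_{K_i}(u)\,e^{b_i}\theta_{M_i}(u)e^{-b_i}.$$

For $u\in R^\times$ define $h(u)=h_1(u)h_2(u)\in C^1(I,R)^\times$, where

$$h_i(u)(t)=\theta_{M_i}(u)\,e^{(1-t)b_i}\,\theta_{M_i}(u^{-1})\,e^{-(1-t)b_i}.$$

Then $h_i(u)(0)=\theta_{K_i}(u)$, and therefore

$$h(u)(0)=\alpha(u),\qquad h(u)(1)=1,\qquad h(1)=1.\tag{5}$$

Both $h(u)$ and $h(u)^{-1}$ are continuous polynomials in the pair $(u,u^{-1})$.

**Step 3: the chart.** Put

$$B=\{\gamma\in C^1(I,R):\gamma(0)=\alpha(\gamma(1))\},\qquad V=C(I,R).$$

The algebra $B$ is moderate by Lemma 2.1, and $B^\times=B\cap C^1(I,R)^\times$.

Identify $a\in A$ with the constant path $1\otimes a$. This inclusion has the continuous linear left inverse $\gamma\mapsto(\omega\otimes\mathrm{id})(\gamma(1))$, where $\omega$ is any state of $S$. So $A$ is a closed unital subalgebra of $B$. Property 3 is clear.

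Define $\kappa\colon B^\times\to V$ and $\Psi\colon V\to B^\times$ by

$$\kappa(\gamma)=\eta^{-1}\eta',\quad\text{where }\eta=h(\gamma(1))^{-1}\gamma,$$

$$\Psi(a)=h\big(E(a)(1)\big)\,E(a).$$

By (5), $\Psi(a)(1)=E(a)(1)$ and $\Psi(a)(0)=\alpha(E(a)(1))$. Hence $\Psi(a)\in B^\times$ and $\kappa(\Psi(a))=a$.

Conversely, let $\gamma\in B^\times$. By (5), $\eta(0)=1$ and $\eta(1)=\gamma(1)$. Thus $\eta=E(\kappa(\gamma))$ and $\Psi(\kappa(\gamma))=\gamma$.

So $\kappa$ is a bijection with $\kappa(1)=0$. We declare it to be a global chart. Two facts follow from the formulas and Lemma 2.2:

- The maps $a\mapsto\Psi(a)$ and $a\mapsto\Psi(a)^{-1}$ are holomorphic into $B$.
- There is a continuous polynomial $\tilde\kappa\colon B\times B\to V$ with $\kappa(\gamma)=\tilde\kappa(\gamma,\gamma^{-1})$.

Together they prove property 2. Property 2 in turn shows that multiplication and inversion in $\mathcal G(A)$ are holomorphic.

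**Step 4: regularity.** Let $j\colon\mathcal G(A)\to B$ be the inclusion. Its differential is injective on each tangent space. Indeed, suppose $dj(v)=0$. Differentiating $\gamma\gamma^{-1}=1$ shows that the differential of $\gamma\mapsto\gamma^{-1}\in B$ also vanishes on $v$. Hence $d\kappa(v)=0$ and $v=0$.

Let $\xi\in C(I,\mathfrak g)$. Apply Lemma 2.2 to the algebra $B$, and put $c=E(dj\circ\xi)$. By property 2, $c$ is a $C^1$ curve in $\mathcal G(A)$, and it is smooth if $\xi$ is. Moreover,

$$dj(c'(t))=c(t)\,dj(\xi(t))=dj\big(c(t).\xi(t)\big).$$

Thus $c'=c.\xi$. By Lemma 2.2 and property 2, $c(1)$ depends holomorphically on $\xi$.

The last assertion of the theorem follows from $V=C(I,S\hat\otimes A)$. ∎

For example, take $A=\prod_nM_n(\mathbb C)$. By the Peter–Weyl theorem, the single separable regular Fréchet–Lie group $\mathcal G(A)$ contains every compact metrizable group.

## 4. Proof of Theorem A

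By Theorem 3.1, it suffices to embed $\Gamma$ in the unit group of a moderate algebra, which must be Fréchet when $\Gamma$ is metrizable. We complete the group algebra $\mathbb C[\Gamma]$, using seminorms in the style of Graev and Arens–Eells.

Finite unions and finite products of thin sets are thin. So we can write $\Gamma=\bigcup_nU_n$ with thin sets $U_1\subseteq U_2\subseteq\cdots$, where $U_1$ is an identity neighbourhood. Put

$$\ell(g)=\min\{n_1+\dots+n_k: k\ge0,\ g\in U_{n_1}\cdots U_{n_k}\}.$$

Then $\ell(gh)\le\ell(g)+\ell(h)$, and $\ell\le1$ on $U_1$. For $r\in\mathbb N$, the set $\{\ell\le r\}\subseteq(U_r)^r$ is thin.

Let $\mathcal P$ be the set of seminorms $p$ on $\mathbb C[\Gamma]$ with the following two properties.

- **(P1)** For some $M\ge1$ we have $p(g)\le M^{1+\ell(g)}$ for all $g\in\Gamma$.
- **(P2)** For every $r$, we have $\sup_{\ell(g)\le r}p(gx-g)\to0$ as $x\to1$ in $\Gamma$.

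The set $\mathcal P$ is closed under finite sums.

**Lemma 4.1.** *For each $p\in\mathcal P$ there is $q\in\mathcal P$ satisfying (1).*

*Proof.* Let $M$ be as in (P1), and put $L=2M$ and $C=2LM^2$. For $x\in U_1$ set

$$\sigma(x)=\sup_{g,h\in\Gamma}\frac{p(g(x-1)h)}{2M^2L^{\ell(g)+\ell(h)}}.$$

By (P1), the quotient is at most $2^{-\ell(g)-\ell(h)}$. In particular $\sigma\le1$. On each set $\{\ell(g)+\ell(h)\le r\}$, the quotient tends to $0$ uniformly as $x\to1$. This follows from thinness, (P2) and the identity

$$g(x-1)h=gh\,(h^{-1}xh-1).$$

Hence $\sigma(x)\to0$ as $x\to1$. Put

$$\rho(x)=\sup_{n\ge1}\big(\sigma(x)/\sqrt{n!}\big)^{1/n}.$$

Then $\rho\le1$, and $\sigma\le\sqrt{n!}\,\rho^n$ for all $n$. Since $(n!)^{-1/(2n)}\to0$, we also have $\rho(x)\to0$ as $x\to1$.

Define two kinds of *atoms*, each with a *cost*:

- the element $g\in\Gamma$, with cost $CL^{\ell(g)}$;
- the element $g(x-1)$, where $g\in\Gamma$ and $x\in U_1$, with cost $CL^{\ell(g)}\rho(x)$.

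Let $q(a)$ be the infimum of $\sum|c_i|\operatorname{cost}(a_i)$ over all ways of writing $a=\sum c_ia_i$ as a finite combination of atoms. Then $q\in\mathcal P$. By multilinearity, it remains to prove

$$p(a_1\cdots a_n)\le\sqrt{n!}\,\prod_i\operatorname{cost}(a_i)$$

for atoms $a_i=g_i$ or $a_i=g_i(x_i-1)$. Put $\lambda=\sum_i\ell(g_i)$.

If all the atoms are of the first kind, then $p(a_1\cdots a_n)\le M^{1+\lambda}\le C^nL^\lambda$, as required.

Otherwise, choose an occurring $x=x_i$ for which $\rho(x_i)$ is smallest, and expand all the other factors $x_j-1$. This writes the product as a sum of at most $2^{n-1}$ terms $\pm g(x-1)h$ with $\ell(g)+\ell(h)\le\lambda+n$. Therefore

$$p(a_1\cdots a_n)\le2^nM^2L^{\lambda+n}\sigma(x)\le\sqrt{n!}\;C^nL^\lambda\rho(x)^n\le\sqrt{n!}\,\prod_i\operatorname{cost}(a_i).$$

The last step uses $\rho\le1$ and the minimality of $\rho(x)$. ∎

Let $W$ run through a base of identity neighbourhoods, chosen countable if $\Gamma$ is metrizable. The Birkhoff–Kakutani construction gives continuous left-invariant pseudometrics $d_W\le1$ with $\{g:d_W(1,g)<1\}\subseteq W$. Put

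$$p_W\Big(\sum c_gg\Big)=\Big|\sum c_g\,d_W(1,g)\Big|.$$

Then $p_W(g)\le1$ and $p_W(gx-g)\le d_W(1,x)$, so $p_W\in\mathcal P$.

Close the family $\{p_W\}$ under finite sums and under a fixed choice $p\mapsto q$ from Lemma 4.1. Let $A$ be the Hausdorff completion of $\mathbb C[\Gamma]$ for the resulting seminorms. Multiplication and (1) extend to $A$ by continuity, so $A$ is moderate. If $\Gamma$ is metrizable, the family is countable and $A$ is Fréchet.

The canonical homomorphism $\Gamma\to A^\times$ is continuous, by (P2) and the continuity of inversion in $\Gamma$. It is a topological embedding, because $p_W(g-1)<1$ implies $g\in W$. ∎

## 5. Proof of Theorem B

**Part 1.** Let $A=\Lambda([1,\infty),\mathbb C)$ and $G=\mathcal G(A)$. Define a homomorphism $c\colon\mathbb R\to A^\times\subseteq G$ by

$$c(t)(s)=e^{its}.$$

It is continuous, because $|c(t)(s)-c(t')(s)|\le\min(2,s|t-t'|)$ and each $w_k$ tends to infinity. If $c$ were differentiable at $t$, it would be differentiable there as a curve in $B$, and hence in $A$. Its derivative would be $s\mapsto ise^{its}$. This function is not $o(s)$, so it does not belong to $A$.

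**Part 2.** Keep this $G$ and $c$. Since $A$ is commutative, $c$ takes values in the centre of $G$.

We claim that there is no *smooth* homomorphism $d\colon\mathbb R\to G$ with central values and $d(1)=c(1)$. Suppose that $d$ is one. For $y\in B$, each $d(t)$ commutes with the units $e^{\lambda y}$ $(\lambda\in\mathbb C)$, and hence with $y$. So $d(t)$ is central in $B$.

For $s\ge1$, consider the continuous unital algebra homomorphism

$$\phi_s\colon B\to S,\qquad\phi_s(\gamma)=(\mathrm{id}\otimes\mathrm{ev}_s)(\gamma(1)).$$

It is surjective, because for $y\in S$ the path $t\mapsto(1-t)\alpha(y)+ty$ lies in $B$. The centre of $S$ is $\mathbb C1$, so $\phi_s\circ d$ is a smooth homomorphism into $\mathbb C^\times$. Consequently

$$\phi_s(d(t))=e^{ta(s)},\qquad\text{where }a=(\omega\otimes\mathrm{id})\big(d'(0)(1)\big)\in A.$$

Setting $t=1$ gives $e^{a(s)}=e^{is}$ for all $s$. By continuity, $a(s)-is$ is constant. This contradicts $a(s)=o(s)$ and proves the claim.

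Now consider the discrete central subgroups

$$N_1=\mathbb Z\times\{1\},\qquad N_2=\{(k,c(k)):k\in\mathbb Z\}$$

of $\mathbb R\times G$. The quotients $G_i=(\mathbb R\times G)/N_i$ are connected Fréchet–Lie groups. They are regular, since evolutions in $\mathbb R\times G$ project to evolutions in $G_i$. The topological automorphism $(t,g)\mapsto(t,c(t)g)$ maps $N_1$ onto $N_2$. Hence $G_1\cong G_2$ as topological groups.

A Lie group isomorphism $G_1\to G_2$ would lift to a smooth automorphism $\Phi$ of the contractible covering group $\mathbb R\times G$, with $\Phi(N_1)=N_2$. For a suitable sign, the $G$-component of $t\mapsto\Phi(\pm t,1)$ would then contradict the claim.

**Part 3.** Take the product algebra $A=\mathbb C^{\mathbb N}$. The homomorphism

$$\ell^2\to A^\times\subseteq\mathcal G(A),\qquad x\mapsto(e^{2\pi inx_n})_n$$

is smooth by property 2 of Theorem 3.1. Its kernel is $\{x\in\ell^2:nx_n\in\mathbb Z\text{ for all }n\}$. This set is totally disconnected. It is not discrete, since it contains the vectors $e_n/n$, where $(e_n)$ is the standard basis. Submanifolds are locally connected, so the kernel is not a submanifold. ∎

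## 6. Proof of Theorem C

We show that a final manifold structure on a suitable $G/H$ would produce a map that the following lemma forbids. The lemma is in the spirit of the rigidity results for smooth maps in [BF66], and it uses Enflo's cube inequality [En69]. In this section $\ell^4$ is the real sequence space.

**Lemma 6.1.** *Let $f$ be a smooth map from the open ball of radius $2$ in $\ell^4$ to a Hilbert space. If its first and third derivatives are bounded, then*

$$\inf_{\|x\|=1}\|f(x)-f(-x)\|=0.$$

*Proof.* Let $M$ bound both derivatives. Fix $m\in\mathbb N$, put $\delta=m^{-1/4}$, and choose disjoint sets $J_1,\dots,J_m\subseteq\mathbb N$, each of size $m^2$. Choose indices $j_i\in J_i$ and signs $\varepsilon_i$, all independently and uniformly at random. Then $x=\delta\sum_i\varepsilon_ie_{j_i}$ is a unit vector. Put

$$y_i=x-\delta\varepsilon_ie_{j_i},\qquad\Delta_i=f(y_i+\delta e_{j_i})-f(y_i-\delta e_{j_i}).$$

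For fixed indices, expand $f(x)=\sum_K\hat f_K\prod_{i\in K}\varepsilon_i$ in Walsh functions. Averaging over the signs gives

$$\mathbb E_\varepsilon\|f(x)-f(-x)\|^2=4\sum_{|K|\text{ odd}}\|\hat f_K\|^2\le4\sum_K|K|\,\|\hat f_K\|^2=\sum_i\mathbb E_\varepsilon\|\Delta_i\|^2.\tag{6}$$

For any bounded operator $L$ from $\ell^4$ to a Hilbert space,

$$\sum_{j\in J_i}\|Le_j\|^2=\mathbb E\Big\|L\sum_{j\in J_i}\pm e_j\Big\|^2\le m\|L\|^2.$$

Since $y_i$ is independent of $j_i$, it follows that $\mathbb E\|f'(y_i)e_{j_i}\|^2\le M^2/m$. Taylor's formula gives

$$\|\Delta_i-2\delta f'(y_i)e_{j_i}\|\le M\delta^3/3.$$

Therefore

$$\mathbb E\|\Delta_i\|^2\le8\delta^2M^2/m+M^2\delta^6=9M^2m^{-3/2}.$$

By (6), $\mathbb E\|f(x)-f(-x)\|^2\le9M^2m^{-1/2}$. Let $m\to\infty$. ∎

### Step 1: a polynomial family of operators

Let $Y_1=\ell^2(\mathbb N,\mathbb C)$ and $Y_2=\ell^2(\mathbb N,\ell^4_{\mathbb C})$. For $x\in\ell^4$ define $\lambda_x\colon Y_1\to Y_2$ and $\mu_x\colon Y_2\to Y_1$ by

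$$\lambda_x\big((c_j)_j\big)=(c_jx)_j,\qquad\mu_x\big((y_j)_j\big)=\Big(\sum_iy_{j,i}\,x_i^3\Big)_j.$$

Both are odd continuous operator-valued polynomials in $x$, and $\mu_x\lambda_x=1$ when $\|x\|=1$.

Let $T$ be the unilateral shift on $Y_1$, and let $Q=1-TT^*$, a projection of rank one. On $Y_1\oplus Y_2$ put

$$u(x)=\begin{pmatrix}T^*&0\\ \lambda_xQ&1+\lambda_x(T-1)\mu_x\end{pmatrix},\qquad v(x)=\begin{pmatrix}T&Q\mu_x\\0&1+\lambda_x(T^*-1)\mu_x\end{pmatrix},\qquad P=\begin{pmatrix}Q&0\\0&0\end{pmatrix}.$$

Using $T^*T=1$ and $QT=T^*Q=0$, matrix multiplication gives

$$u(x)v(x)=v(x)u(x)=1,\qquad u(-x)=u(x)(1-2P)\qquad(\|x\|=1).\tag{7}$$

Let $D$ be the separable unital Banach algebra generated by $P$ and all $u(x)$ and $v(x)$. Put $D_0=\operatorname{span}\{1,P\}$. Since $P$ has rank one, the formula $PdP=\chi(d)P$ defines a bounded linear functional $\chi$ on $D$.

### Step 2: the groups

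Put

$$A=\Lambda(\mathbb N,D),\qquad A_0=\Lambda(\mathbb N,D_0),\qquad G=\mathcal G(A),\qquad H=\mathcal G(A_0).$$

We use the notation $B,V,\kappa,\Psi$ of Section 3 for $A$.

A bounded linear projection $D\to D_0$ induces a continuous projection $A\to A_0$. Hence $S\hat\otimes A_0$ is a complemented subalgebra of $S\hat\otimes A$, and $V_0=C(I,S\hat\otimes A_0)$ is complemented in $V$. The formulas of Section 3 for $A$ restrict to those for $A_0$. Thus $H\le G$ and $\kappa(H)=V_0$. Both groups are regular, and $V$ is a separable Fréchet space.

Let $\Pi_0\in A\subseteq B$ be the constant sequence with value $P$. Since $A_0$ is commutative, $\Pi_0$ commutes with $H$.

Define continuous linear maps $\chi_n\colon B\to S$ by

$$\chi_n(\gamma)=\big(\mathrm{id}\otimes(\chi\circ\mathrm{ev}_n)\big)(\gamma(1)).$$

For $y\in S\hat\otimes D$ we have $(1\otimes P)y(1\otimes P)=(\mathrm{id}\otimes\chi)(y)\otimes P$. It follows that $\chi_n$ is a unital homomorphism on the commutant of $\Pi_0$ in $B$. Moreover, since $w_0(n)=n$, the formula

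$$p(\gamma)=\sup_n\|\chi_n(\gamma)\|/n$$

defines a continuous seminorm on $B$.

### Step 3: a manifold structure gives an equivariant map

Suppose that $G/H$ has a final manifold structure. The smooth map $g\mapsto g\Pi_0g^{-1}$ then descends to a smooth map $\Pi\colon G/H\to B$ whose values are idempotents. Use a chart to identify a neighbourhood of $\pi(1)$ with a convex open set $O$, so that $\pi(1)=0$.

We apply Kato's parallel transport [Ka66, II.§4.2] along rays. For $m\in O$ put

$$\Pi_t=\Pi(tm),\qquad a_m(t)=\Pi_t\Pi_t'-\Pi_t'\Pi_t.$$

Differentiating $\Pi_t^2=\Pi_t$ gives $\Pi_t'=\Pi_t'\Pi_t+\Pi_t\Pi_t'$ and $\Pi_t\Pi_t'\Pi_t=0$. Hence $\Pi_t'+[a_m(t),\Pi_t]=0$. With Lemma 2.2 applied to $B$, this says that $E(a_m)(t)\,\Pi_t\,E(a_m)(t)^{-1}$ is constant in $t$. So $\tau(m)=E(a_m)(1)$ satisfies

$$\tau(m)\Pi(m)\tau(m)^{-1}=\Pi_0.$$

The map $(m,t)\mapsto a_m(t)$ is smooth, so $m\mapsto a_m\in C(I,B)$ is smooth. By Lemma 2.2 and Theorem 3.1, $\tau\colon O\to G$ is smooth.

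On the open set $\pi^{-1}(O)$ define the smooth $G$-valued map $r(g)=\tau(\pi(g))\,g$. Then

$$r(g)\text{ commutes with }\Pi_0,\qquad r(gz)=r(g)z\quad(z\in H).\tag{8}$$

Put $\tilde r=r\circ\Psi$, regarded as a $B$-valued map defined near $0\in V$. The derivatives $d^j\tilde r$ are continuous and are multilinear in the directions. So there are a continuous seminorm $N$ on $V$ and a constant $C$ such that $\tilde r$ is defined on $\{N<1\}$ and, whenever $N(a)<1$,

$$p\big(\tilde r(a)^{-1}\big)\le C,\qquad p\big(d^j\tilde r(a;y_1,\dots,y_j)\big)\le N(y_1)\cdots N(y_j)\quad(j=1,2,3).\tag{9}$$

### Step 4: the contradiction

For $\|x\|=1$, let $g_n(x)\in A^\times\subseteq G$ be the sequence with $u(x)$ in position $n$ and $1$ elsewhere. Define $z_n\in A_0^\times\subseteq H$ in the same way from $1-2P$. By (7),

$$g_n(-x)=g_n(x)z_n,\qquad\chi_n(z_n)=-1.\tag{10}$$

Let $V_D=C(I,S\hat\otimes D)$, a Banach space. Let $\iota_n\colon V_D\to V$ be the linear map induced by placing an element of $D$ in position $n$ and zero elsewhere. The seminorm $N$ is dominated by a multiple of the norm on $V$ induced by some $\|\cdot\|_k$. Hence

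$$N(\iota_ny)\le C'\|y\|/w_k(n),\tag{11}$$

with $C'$ and $k$ independent of $n$.

Let $\tilde\kappa_D$ be the polynomial of Section 3 for the algebra $D$, and put $\beta(x)=\tilde\kappa_D(u(x),v(x))$. This is a continuous polynomial $\ell^4\to V_D$. In particular, $\beta$ and its derivatives are bounded on bounded sets.

The algebra $A$ is the direct product of $\Lambda(\mathbb N\setminus\{n\},D)$ and $D$. The formula for $\kappa$ acts componentwise on this product, and $\kappa(1)=0$. Therefore

$$\kappa(g_n(x))=\iota_n\beta(x)\qquad(\|x\|=1).$$

By (11), we can fix $n$ so large that $N(\iota_n\beta(x))<1$ whenever $\|x\|<2$. Fix a unit vector $\zeta\in\ell^2$, recall that $S\subseteq\mathcal B(\ell^2)$, and define

$$f(x)=\chi_n\big(\tilde r(\iota_n\beta(x))\big)\,\zeta\in\ell^2\qquad(\|x\|<2).$$

This map is smooth. By (9), (11), the bound $\|\chi_n(\cdot)\|\le np(\cdot)$ and the chain rule, its first three derivatives are bounded.

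Now let $\|x\|=1$, so that $f(x)=\chi_n(r(g_n(x)))\zeta$. Since $\chi_n$ is multiplicative on the commutant of $\Pi_0$, (8) and (10) give $f(-x)=-f(x)$. For the same reason, the operator $\chi_n(r(g_n(x)))$ has the inverse $\chi_n(r(g_n(x))^{-1})$, whose norm is at most $nC$ by (9). Thus

$$\|f(x)-f(-x)\|=2\|f(x)\|\ge\frac2{nC}\qquad(\|x\|=1).$$

This contradicts Lemma 6.1. ∎

## 7. Proof of Theorem D

Let $\mathcal W$ be a family of weights $w\colon\mathbb N\to(0,1]$ that is closed under finite maxima and square roots. Let $X$ be the space of real sequences $x$ with

$$p_w(x)=\sup_nw_n|x_n|<\infty\qquad\text{for all }w\in\mathcal W.$$

With these seminorms, $X$ is a complete locally convex space containing $\ell^\infty$. It is a topological algebra, because $p_w(xy)\le p_{\sqrt w}(x)\,p_{\sqrt w}(y)$.

**Lemma 7.1.** *Let $F\colon\mathbb R^d\to\mathbb R$ be smooth. Suppose that $F$ and each of its partial derivatives of every order have polynomial growth. Then applying $F$ coordinatewise defines a smooth map $F_*\colon X^d\to X$.*

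*Proof.* For suitable $C$ and $m$, the following inequalities hold coordinatewise for all $x,y\in X^d$ and $|t|\le1$:

$$|F(x)|\le C(1+|x|)^m,$$

$$|F(x+y)-F(x)|\le C(1+|x|+|y|)^m|y|,$$

$$|F(x+ty)-F(x)-t\,dF(x;y)|\le Ct^2(1+|x|+|y|)^m|y|^2.$$

Now $X$ is a topological algebra whose seminorms are monotone in $|x|$. So these inequalities show, in order, that $F_*$ takes values in $X$, that it is continuous, and that $d(F_*)=(dF)_*$. The function $dF\colon\mathbb R^{2d}\to\mathbb R$ again satisfies the hypothesis, so induction finishes the proof. ∎

Apply the lemma to the abelian group law

$$s*t=\sinh(\operatorname{arsinh}s+\operatorname{arsinh}t)=s\sqrt{1+t^2}+t\sqrt{1+s^2},$$

whose inversion is $s\mapsto-s$. It shows that $G=(X,*)$ is a contractible abelian Lie group. Its Lie algebra is $X$ with the zero bracket.

The coordinate maps $G\to(\mathbb R,*)$ are smooth homomorphisms. So a smooth one-parameter subgroup with initial velocity $v\in X$ must be

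$$t\mapsto(\sinh(tv_n))_n.\tag{12}$$

**Part 1.** Take the weights $w_n=e^{-n/k}$ for $k\in\mathbb N$. Then $X$ is a Fréchet space, and it is nuclear by the Grothendieck–Pietsch criterion. The sequence $v_n=n$ lies in $X$, but $(\sinh(tn))_n\notin X$ for every $t\ne0$. So $G$ has no exponential function. Since $(X,+)$ has one, the two Lie groups are not isomorphic.

**Part 2.** Take the weights $w_n=\max(e^{-n/k},1_Z(n))$, where $k\in\mathbb N$ and $Z\subseteq\mathbb N$ has density zero. An unbounded sequence is unbounded on some set of density zero, so $X=\ell^\infty$ as a vector space.

For every $v\in X$, the curve (12) is smooth for the supremum norm, and hence smooth in $X$. Thus $\exp_G(v)=(\sinh v_n)_n$ exists for all $v$. Every zero-neighbourhood of $X$ contains $n^2e_n$ for infinitely many $n$, whereas $e^{-n}\sinh(n^2)\to\infty$. So $\exp_G$ is discontinuous at $0$. ∎

*Remark.* A remark in [HS26, §2] states that all connected abelian Lie groups with Mackey complete model space are regular. Theorem D shows that this is not so. The known structure theorem ([MT99]; see [Gl06, §4]) says only that such a group is regular *if and only if* it is a quotient of its model space by a discrete subgroup.
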